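\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\pf}{\noindent{\bf Proof.} }

\begin{document}

\title{Barriers for Bak--Sneppen avalanches\\ and the time to reach equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the relaxation of the Bak--Sneppen model on a circle of $N$ sites: at each step the least fit species and its two neighbours receive new random fitnesses. The stationary state for large $N$ has recently been identified in \cite{H1}. For the time needed to reach it, the orders $N^2$, $N^{2.43}$ and $N^3$ have been proposed on numerical grounds. We prove that the total variation mixing time is, up to constant factors, the duration of an avalanche of spatial size $N$ on the line, as predicted in \cite{PMB}, and that it lies between $cN^{11/5}$ and $CN^{13/5}$. We also prove that mixing is polynomial on all Cayley graphs of bounded degree. The main tool is a pair of barriers in the mass transport order, reminiscent of those in \cite{DFPS}.
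\end{abstract}

\paragraph{Keywords} Bak--Sneppen model. Mixing time. Self-organized criticality. Barriers.

\section{Introduction}

The Bak--Sneppen model \cite{BS} belongs to the family of evolution models where selection acts by eliminating the least fit, and it is a standard example of self-organized criticality. There are $N$ species on a circle, each with a fitness. At every step the species of lowest fitness and its two neighbours are given new independent fitnesses. In biological terms, an extinction changes the environment of the species which depended on the extinct one. No parameter is tuned, and yet the fitnesses rise above a threshold, after which the activity comes in bursts of all sizes, called avalanches.

Two questions arise: what is the equilibrium, and how long does it take to get there? The first now has an answer. Meester and Znamenski proved in \cite{MZ1} that the equilibrium stays non trivial as $N\to\infty$, and in \cite{MZ2} they reduced its conjectured description to the equality of two critical thresholds. H\'enard \cite{H1} has proved this equality, and has shown that on tori of any dimension the stationary fitnesses become independent with a sharp lower cutoff. See also \cite{H2} for the critical avalanches of an anisotropic variant.

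This paper is about the second question. Paczuski, Maslov and Bak \cite{PMB} described the transient through the ``gap'' $g$, the largest value taken so far by the minimal fitness. With exponentially distributed fitnesses, their equation for the gap after $n$ steps reads
\begin{equation}\label{gapeq}
\frac{dg}{dn}=\frac1{N\,m(g)},
\end{equation}
where $m(t)$ is the mean duration of an avalanche at level $t$. They argued that the transient ends when avalanches become as wide as the system. It should then last $N^D$ steps, where $D$ is the exponent relating the duration of an avalanche to its width. Simulations give $D\approx2.43$ \cite{G,PMB}. Fish and Veerman \cite{FV} instead report evidence that $N^3$ steps are needed, against earlier suggestions of order $N^2$. We are not aware of any rigorous subexponential upper bound on the mixing time.

We prove the relation predicted in \cite{PMB}, up to constant factors, and we confine the exponent to the interval $[11/5,13/5]$. In particular $N^2$ steps are too few and $N^3$ are more than necessary. We do not prove that the exponent $D$ exists as a limit.

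The method has a parallel in the work of De Masi, Ferrari, Presutti and Soprano-Loto \cite{DFPS} on branching Brownian motions with selection. There the true evolution is squeezed, in the mass transport order, between two simpler ones, called barriers, obtained by postponing or anticipating the removal of the least fit particles. We squeeze in the same order the law of the right end of an avalanche, with the level in the role of time. This law has no closed equation, because the two ends are correlated, and our barriers replace the correlation by its extreme values. Unlike those of \cite{DFPS}, they do not merge in a limit. They are nevertheless close enough to control all the relevant scales. The other new ingredient is a coupling which removes a time delay between two copies of the process, one scale after another.

Sections \ref{sec2} and \ref{sec3} contain the definitions and the statements. The plan of the proofs is at the end of Section \ref{sec3}.

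\section{The model}\label{sec2}

{\it The process.}

\noindent A configuration is an element $f$ of $[0,\infty)^{\Z_N}$, $N\ge3$. In one step we find the site $x$ where $f$ is minimal, with a fixed rule for ties, and we \emph{renew} $x-1,x,x+1$: their fitnesses are replaced by independent exponential variables of mean one. The map $y\mapsto1-e^{-y}$ gives the usual model with uniform fitnesses. We write $\mathcal P$ for the transition kernel, and $\nu_t$ for the law of independent fitnesses distributed as $t+{\rm Exp}(1)$. There is a unique stationary law $\pi$, see Subsection \ref{upper}.

\smallskip
{\it The mixing times.}

\noindent With $\|\cdot\|$ the total variation distance, we set
\[
\tmix(\eps)=\min\{n:\sup_f\|\mathcal P^n(f,\cdot)-\pi\|\le\eps\},\quad
\tmix^0(\eps)=\min\{n:\|\nu_0\mathcal P^n-\pi\|\le\eps\}.
\]
The second refers to the initial condition normally used in simulations.

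\smallskip
{\it The avalanches.}

\noindent On $\Z$ or on $\Z_N$, give fitness $+\infty$ to all sites. Renew $-1,0,1$ in the first step, and continue with the rule above. The \emph{$t$-avalanche} is this evolution, stopped as soon as all fitnesses exceed the \emph{level} $t$. Its \emph{duration} $\eta_t$ is the number of steps, and its \emph{range} $\xi_t$ is the set of renewed sites. Both increase with $t$. On $\Z$ we write $\xi_t=[-L_t,R_t]\cap\Z$, $a_t=|\xi_t|\le3\eta_t$, and
\[
\chi(t)=E[a_t],\qquad m(t)=E[\eta_t],\qquad t_c=\sup\{t:\chi(t)<\infty\}.
\]
For $t<t_c$ the \emph{characteristic width} and the \emph{characteristic duration} are
\begin{equation}\label{scales}
\ell(t)=\frac{E[a_t^2]}{E[a_t]},\qquad \tau(t)=\frac{E[\eta_t^2]}{E[\eta_t]}.
\end{equation}
We will see that they are finite and continuous, and that they diverge at $t_c$. We also set $M(t)=\int_0^tm(v)\,dv$.

Quantities on $\Z_N$ carry an index $N$. After the first step the range grows by at most one site per step. Hence the avalanches on $\Z$ and $\Z_N$ can be coupled so that they agree until the range has $N$ sites. In particular the range on $\Z_N$ has size $a_t\wedge N$.

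\smallskip
{\it The order between measures.}

\noindent As in \cite{DFPS}, a law on $\mathbb R$ is below another in the mass transport order if it gives less mass to every half line $[r,\infty)$. Equivalently, it gives a smaller mean to every nondecreasing function.

\smallskip
{\it Constants.}

\noindent The letters $c,C$ denote positive constants, independent of $t$ and $N$, whose value may change. We write $u\asymp v$ if $cv\le u\le Cv$.

\section{Main results}\label{sec3}

Our first theorem identifies the order of the mixing time in terms of avalanches on the line. Let $t_N$ be the smallest level with $\ell(t_N)=N$.

\begin{theorem}\label{thmA}
For every $\eps\in(0,1)$ there are $c$ and $C$ such that, for all large $N$,
\[
c\,\tau(t_N)\le\tmix^0(\eps)\le\tmix(\eps)\le C\,\tau(t_N).
\]
\end{theorem}

The second one bounds the duration in terms of the width.

\begin{theorem}\label{thmB}
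For all $t<t_c$ we have $c\,\ell(t)^{11/5}\le\tau(t)\le C\,\ell(t)^{13/5}$. Consequently, for every $\eps\in(0,1)$ and all large $N$, with constants depending on $\eps$,
\[
cN^{11/5}\le\tmix^0(\eps)\le\tmix(\eps)\le CN^{13/5}.
\]
\end{theorem}

Before equilibrium is reached, the lower edge of the fitness profile moves deterministically. Let $S_t$ be the number of steps until all fitnesses exceed $t$.

\begin{theorem}\label{thmC}
Start the process from $\nu_0$. If $m(t)\ge2$ and $\ell(t)\le N$, then
\[
E\Big[\Big(\frac{S_t}{NM(t)}-1\Big)^2\Big]\le C\,\frac{\ell(t)}N .
\]
\end{theorem}

This is the integrated form of \eqref{gapeq}. By \eqref{growth} and \eqref{half} below, the error vanishes as long as $NM(t)=o(\tau(t_N))$. Thus the gap equation holds on all time scales shorter than the mixing time.

Polynomial mixing does not depend on the geometry of the circle. Let $G$ be a finite group with $V\ge2$ elements, and let $U$ be a symmetric generating set containing the identity. In the model on $G$, a minimum at $x$ renews the set $xU$.

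\begin{theorem}\label{thmD}
There is $C$, depending only on $|U|$, such that $\tmix(1/4)\le V^C$. In particular the mixing time on $\Z_N^d$ is polynomial in $N$ for every $d$.
\end{theorem}

\noindent{\bf Outline of the paper.} Section \ref{sec4} represents the avalanches by a Poisson process. In Section \ref{sec5} we introduce the barriers and prove the bounds on $\tau$ in Theorem \ref{thmB}. In Section \ref{sec6} we prove Theorems \ref{thmC} and \ref{thmA}, using a coupling which is constructed in Section \ref{sec7}. Theorem \ref{thmD} is proved in Section \ref{sec8}. The Appendix contains the inequalities in one variable to which the barriers are reduced.

\section{Probabilistic representation of the avalanches}\label{sec4}

The representation in this section is due to Meester and Znamenski \cite{MZ1,MZ2}, and the resulting identities for moments go back to \cite{PMB,M}. We include the proofs. All levels are allowed on $\Z_N$, while on $\Z$ we take $t<t_c$.

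\subsection{The triggers}

If the range has at most $k$ sites, then $k$ consecutive steps which produce only values above $t$ end the avalanche. So $\eta_t$ has geometric tails on $\Z_N$, and it is almost surely finite on $\Z$.

\begin{lemma}\label{fresh}
Given $(\xi_t,\eta_t)$, the fitnesses on $\xi_t$ at the end of the $t$-avalanche are independent and distributed as $t+{\rm Exp}(1)$.
\end{lemma}

\pf The sequence of renewed sites and the duration depend on each sampled value $Y$ only through $Y\wedge t$. Given these truncated values, the overshoots of the samples which exceed $t$ are independent exponentials. The final fitnesses are distinct samples of this kind. \qed

\medskip
Let $\mu_v$ be the law of $(\xi_v,\eta_v)$. A \emph{trigger} is a point $(x,v,A,k)$ of a Poisson process with intensity $dv\,\mu_v(dA,dk)$ at each site $x$. We call $v$ its level and $(A,k)$ its mark.

Suppose that the initial fitnesses are independent exponentials on a finite set $\Lambda$, and have given values $f(x)\in[0,\infty]$ outside $\Lambda$. On $\Z$ we only consider $f\equiv\infty$. Let $\Lambda_t$ be the union of $\Lambda$ with the sites renewed in the first $S_t$ steps.

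\begin{proposition}\label{graphical}
The process $(\Lambda_t,S_t)$ can be realized by starting from $(\Lambda,0)$ and going through the levels in increasing order, with the following rules.
\begin{itemize}
\item[(i)] A trigger $(x,v,A,k)$ with $x$ in the current set adds $x+A$ to the set and $k$ to the number of steps.
\item[(ii)] At the level $v=f(x)$, if $x$ is not yet in the current set, the same happens with an independent mark of law $\mu_v$.
\end{itemize}
\end{proposition}

\pf Suppose inductively that, given the jumps so far, the fitnesses on the current set are independent copies of $v+{\rm Exp}(1)$, and that the others have their initial values, all at least $v$. The former can be seen as the first points after $v$ of independent Poisson processes of rate one. Let $w$ be the minimal fitness and $x$ its site. Given $(x,w)$, the other fitnesses on the current set are independent copies of $w+{\rm Exp}(1)$.

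The next steps form a $w$-avalanche from $x$. Indeed, as long as one of the new values is below $w$, no older value is minimal. This avalanche uses only new samples, so it is independent of the past. By Lemma \ref{fresh}, at its end the induction hypothesis holds at level $w$ for the enlarged set. \qed

\medskip
The avalanche after its first step is the case $\Lambda=\{-1,0,1\}$, $f\equiv\infty$. Let $(\xi',\eta')$ denote an independent copy of $(\xi,\eta)=(\xi_t,\eta_t)$. For $F\ge0$ nondecreasing in both arguments, the compensation formula gives
\begin{equation}\label{master}
\frac d{dt}E[F(\xi,\eta)]=E\sum_{x\in\xi}\big\{F(\xi\cup(x+\xi'),\eta+\eta')-F(\xi,\eta)\big\}.
\end{equation}
This identity and the differential inequalities derived from it are meant in integrated form.

\subsection{A priori bounds}

\begin{lemma}\label{apriori}
We have $t_c>0$, and if $t_c<\infty$ then $\chi(t)\to\infty$ as $t\uparrow t_c$. For $t<t_c$ all moments of $\eta_t$ and $a_t$ are finite, and
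\begin{equation}\label{gamma}
m(t)=\exp\int_0^t\chi(v)\,dv,\qquad m_N(t)=\exp\int_0^t\chi_N(v)\,dv\le m(t).
\end{equation}
\end{lemma}

\pf By \eqref{master}, $\frac d{dt}\chi_N\le\chi_N^2$. Since $\chi_N\uparrow\chi$, we get $\chi(t+\delta)\le\chi(t)/(1-\delta\chi(t))$ whenever $\delta\chi(t)<1$. As $\chi(0)=3$, the first two claims follow.

Next take $F=(\eta\wedge n)^p$, with $p$ an integer. For $p=1$ the right side of \eqref{master} is at most $\chi E[F]$. For $p\ge2$ each term is at most $2^p\mathbf 1_{\eta<n}\{\eta^{p-1}\eta'+(\eta'\wedge n)^p\}$. Since $a\le3\eta$, the right side is then at most $2^p(3m+\chi)E[F]$. Gronwall's lemma bounds the moments uniformly in $n$. Finally $F=\eta$ gives \eqref{gamma}. \qed

\section{The deterministic barriers}\label{sec5}

In this section the avalanches are on $\Z$ and $t<t_c$, unless otherwise stated.

\subsection{Definition of the barriers}

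Put $\rho=R_t+\frac12$ and $\lambda=L_t+\frac12$. These two variables have the same law, and $a_t=\lambda+\rho$. Let $\rho'$ be an independent copy of $\rho$. Let $F$ be nondecreasing, of polynomial growth and zero on $(-\infty,0]$. By \eqref{master},
\begin{equation}\label{right}
\frac d{dt}E[F(\rho)]=E\sum_{-\lambda<x<\rho}\big[F(x+\rho')-F(\rho)\big]_+ ,
\end{equation}
where $x$ is an integer. The terms with $x\ge0$ involve only the law of $\rho$. They correspond to the closed equation of the anisotropic model \cite{MDMZ}. The terms with $x<0$ involve the joint law of the two ends.

We define the \emph{lower barrier} by treating the avalanche as if it were symmetric. We define the \emph{upper barrier} by letting the triggers on the left act as if nothing had been covered on the right:
\begin{align*}
Q^-F(\rho,\rho')&=\sum_{-\rho<x<\rho}\big[F(x+\rho')-F(\rho)\big]_+,\\
Q^+F(\rho,\rho')&=\sum_{0\le x<\rho}\big[F(x+\rho')-F(\rho)\big]_++\sum_{-\rho<x<0}F(x+\rho').
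\end{align*}
The next statement is the infinitesimal form of an inequality in the mass transport order. Both bounds depend only on the law of $\rho$.

\begin{proposition}\label{barriers}
For $F$ as above,
\[
E[Q^-F(\rho,\rho')]\le\frac d{dt}E[F(\rho)]\le E[Q^+F(\rho,\rho')].
\]
\end{proposition}

\pf Fix $x<0$ and condition on $\rho'$. The function $\psi(r)=[F(x+\rho')-F(r)]_+$ is nonincreasing, so
\[
\big(\mathbf 1_{\lambda>|x|}-\mathbf 1_{\rho>|x|}\big)\big(\psi(\rho)-\psi(|x|)\big)\ge0 .
\]
The first factor has mean zero. Hence $E[\mathbf 1_{\lambda>|x|}\psi(\rho)]\ge E[\mathbf 1_{\rho>|x|}\psi(\rho)]$, which gives the lower bound. For the upper bound use $\psi\le F(x+\rho')$ and $P[\lambda>|x|]=P[\rho>|x|]$. \qed

\subsection{Growth of the moments}

Write $z_p(t)=E[\rho^p]$, so that $\chi=2z_1$. A dot denotes the derivative in $t$.

\begin{proposition}\label{moments}
We have
\begin{gather}
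\tfrac29\chi^2\le\dot\chi\le\tfrac12\chi^2,\qquad \tfrac23\chi-C\le\dot z_2/z_2\le C\chi,\qquad
\dot z_5\le\chi z_5+Cz_2z_4,\label{mom1}\\
\dot z_{5/2}/z_{5/2}\le\tfrac98\chi,\qquad \dot z_{13/5}/z_{13/5}\ge\chi-C.\label{mom2}
\end{gather}
In particular $t_c\le3/2$.
\end{proposition}

\pf Take $F(y)=y_+^p$ with $p\ge1$, and set $\phi(x)=[(x+\rho')_+^p-\rho^p]_+$. Define
\[
H_p^-(\rho,\rho')=\int_{-\rho}^\rho\phi(x)\,dx,\qquad
H_p^+(\rho,\rho')=\int_0^\rho\phi(x)\,dx+\int_{-\rho}^0(x+\rho')_+^p\,dx .
\]
The function $\phi$ is convex and nondecreasing. So, with $\phi'$ its right derivative,
\[
0\le\int_{x-1/2}^{x+1/2}\phi-\phi(x)\le\tfrac18\big\{\phi'(x+\tfrac12)-\phi'(x-\tfrac12)\big\}.
\]
The first inequality holds also for the convex function $(x+\rho')_+^p\ge\phi(x)$. Summing over $x$ gives $Q^+F\le H_p^+$ and $Q^-F\ge H_p^--\frac p8(\rho+\rho')^{p-1}$. By Proposition \ref{barriers},
\begin{equation}\label{sandwich}
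E[H_p^-]-\tfrac p8E[(\rho+\rho')^{p-1}]\le\dot z_p\le E[H_p^+].
\end{equation}
The subtracted term is $1/8$ for $p=1$, and it is at most $Cz_p$ in general.

The functions $H_p^\pm$ are homogeneous of degree $p+1$, and $\rho,\rho'$ are exchangeable. We therefore set
\begin{equation}\label{hdef}
h_p^\pm(b)=H_p^\pm(1,b)+H_p^\pm(b,1),\qquad 0<b\le1 .
\end{equation}
If $h_p^+(b)\le2\gamma(b+b^p)$ for all $b$, then
\[
E[H_p^+]\le\gamma E[\rho'\rho^p+\rho\rho'^p]=\gamma\chi z_p .
\]
The same implication holds for $h_p^-$ with the inequalities reversed. Lemma \ref{calc} provides the upper bound with $\gamma=\frac12,C,\frac98$ for $p=1,2,\frac52$ respectively. It provides the lower bound with $\gamma=\frac14,\frac23,1$ for $p=1,2,\frac{13}5$. It also gives $h_5^+\le2b+Cb^2$, whence $E[H_5^+]\le\chi z_5+Cz_2z_4$. We insert these bounds in \eqref{sandwich}. For $p=1$ we use $(\chi^2-1)/4\ge\frac29\chi^2$, which holds since $\chi\ge3$. The bound on $t_c$ follows from $\dot\chi\ge\frac29\chi^2$. \qed

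\medskip
We introduce
\[
q(t)=\frac{\chi(t)}{\ell(t)},\qquad T(t)=\frac{m(t)}{q(t)}=\frac{\ell(t)m(t)}{\chi(t)} .
\]
It will turn out that an avalanche reaches width $\ell$ and duration $T$ with probability of order $q$. Note that $\ell\ge\chi$, so $T\ge1$ and $\ell$ diverges at $t_c$.

\begin{proposition}\label{regular}
For $s\le t<t_c$ and $\Gamma=m(t)/m(s)$,
\begin{equation}\label{growth}
1\le\frac{\chi(t)}{\chi(s)}\le\Gamma^{1/2},\qquad
c\,\Gamma^{1/6}\le\frac{\ell(t)}{\ell(s)}\le C\,\Gamma^C,\qquad
c\,\Gamma^{1/2}\le\frac{T(t)}{T(s)}\le C\,\Gamma^C .
\end{equation}
Moreover
\begin{equation}\label{allmom}
z_p\asymp\chi\ell^{p-1}\quad(2\le p\le5),\qquad
\int_0^tE[a_v^2]\,dv\le C\ell(t),\qquad M(t)\le\frac{2m(t)}{\chi(t)} .
\end{equation}
\end{proposition}

\pf We have $z_2/z_1\le\ell\le2z_2/z_1$ and $\log\Gamma=\int_s^t\chi$. So \eqref{growth} follows by integrating \eqref{mom1}, using $\frac23-\frac12=\frac16$ and $t_c\le\frac32$.

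Let $\Theta=z_5z_1^3/z_2^4$. H\"older's inequality $z_4\le z_5^{3/4}z_1^{1/4}$ gives $z_2z_4/z_5\le z_1\Theta^{-1/4}$. By \eqref{mom1},
\[
\dot\Theta/\Theta\le\chi\big(1+\tfrac32-\tfrac83+C\Theta^{-1/4}\big)+C
=\chi\big(-\tfrac16+C\Theta^{-1/4}\big)+C .
\]
Thus $\dot\Theta/\Theta\le C$ whenever $\Theta$ exceeds a constant, and $\Theta$ is bounded on $[0,t_c)$. Jensen's inequality for the size biased law of $\rho$ gives
\[
(z_2/z_1)^{p-1}\le z_p/z_1\le(z_5/z_1)^{(p-1)/4},
\]
which proves the first claim in \eqref{allmom}. For the other two, write $E[a_v^2]=\chi(v)\ell(v)$ and $m(v)=\chi(v)\cdot m(v)/\chi(v)$. Then apply \eqref{growth} and the bound $\int_0^t\chi(v)(m(v)/m(t))^\alpha dv\le1/\alpha$, with $\alpha=\frac16$ and $\alpha=\frac12$. \qed

\medskip
By \eqref{growth}, $m$ increases continuously from $1$ to $\infty$ on $[0,t_c)$. When $m(t)\ge2$ we define $t^-$ by $m(t^-)=m(t)/2$. Each of $\chi,\ell,q,T$ varies by a bounded factor on $[t^-,t]$. Since $\int_{t^-}^t\chi=\log2$,
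\begin{equation}\label{half}
t-t^-\asymp1/\chi(t),\qquad M(t)\asymp m(t)/\chi(t).
\end{equation}

\subsection{Large avalanches}

\begin{lemma}\label{wide}
For every $A\ge1$ there is $c_A>0$ such that $P[L_t\wedge R_t\ge A\ell(t)]\ge c_Aq(t)$ whenever $m(t)\ge2$.
\end{lemma}

\pf Let $y=z_2/(2z_1)$. By Cauchy--Schwarz, $z_2\le yz_1+(z_4P[\rho>y])^{1/2}$. Hence $P[\rho>y]\ge z_2^2/(4z_4)\ge cq$ by \eqref{allmom}. Since $R\ge2\rho/3$, we get $P[R\ge\ell/6]\ge cq$ at every level. Set $r=\lceil\ell(t^-)/6\rceil$. By monotonicity and symmetry,
\[
P[L_v\ge r]=P[R_v\ge r]\ge cq(t)\qquad(t^-\le v\le t).
\]
Suppose that $R_{t^-}\ge r$, and divide $(t^-,t]$ into $2j$ equal intervals. In each of the first $j$ intervals we ask for a trigger whose mark contains $[0,r]\cap\Z$, at one of the $\lceil r/2\rceil$ rightmost sites of the range present at the start of the interval. The right end then gains at least $r/2$ during that interval. In the last $j$ intervals we ask for the mirror event. By \eqref{half}, each request has conditional probability at least $1-\exp\{-crq/(j\chi)\}\ge c/j$. It suffices to take $j$ a large multiple of $A$. \qed

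\begin{lemma}\label{long}
Both on $\Z$ and on $\Z_N$ we have $E[\eta_t^2]\le CT(t)E[\eta_t]$. On $\Z$, if $m(t)\ge4$, then $P[\eta_t\ge cT(t)]\ge cq(t)$.
\end{lemma}

\pf We write the first part with the notation of $\Z$. Ranges are intervals, so
\[
\sum_{x\in\xi}|(x+\xi')\setminus\xi|=\sum_{y\in\xi'}|(\xi+y)\setminus\xi|\le\sum_{y\in\xi'}|y|\le a'^2 .
\]
Let $J=E[\eta a]$. From \eqref{master} we get
\[
\dot J\le\chi J+2mE[a^2],\qquad \frac d{dt}E[\eta^2]=\chi E[\eta^2]+2mJ .
\]
Since $\dot m=\chi m$, the first inequality and \eqref{allmom} give $J/m\le3+2\int_0^tE[a_v^2]dv\le C\ell$. The second identity then gives
\[
E[\eta^2]/m=1+2\int_0^tJ\le1+C\ell(t)M(t)\le CT(t).
\]
On $\Z_N$ ranges are arcs and the same computation applies, since $m_N$ and $E[(a\wedge N)^2]$ are bounded by their values on $\Z$.

For the second part, Lemma \ref{wide} shows that $a_{t^-}\ge\ell(t^-)$ with probability at least $cq$. On this event choose $\lceil\ell(t^-)\rceil$ sites of $\xi_{t^-}$. The durations of the triggers at these sites with level in $(t^-,t]$ all contribute to $\eta_t$. Their sum is compound Poisson. Its mean is of order $\ell m/\chi=T$, and its variance is at most $C\ell\chi^{-1}mT=CT^2$. The Paley--Zygmund inequality concludes the proof. \qed

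\subsection{Proof of Theorem \ref{thmB}}

Lemma \ref{long} gives $\tau\le CT$. It also gives $E[\eta^2]\ge cT^2q=cTm$ when $m\ge4$. When $m<4$, $T$ is bounded and $\tau\ge1$. Thus
\begin{equation}\label{tauT}
\tau(t)\asymp T(t)\qquad(t<t_c).
\end{equation}
Integrating the second inequality in \eqref{mom2} and using \eqref{allmom},
\[
m\le Cz_{13/5}\le C\chi\ell^{8/5},\qquad\text{so that}\quad T\le C\ell^{13/5}.
\]
In the same way the first inequality gives $\chi\ell^{3/2}\le Cm^{9/8}$. By \eqref{growth} with $s=0$ we have $\chi\le9m/\chi$. Hence
\[
\ell^{3/2}\le C(m/\chi)^{9/8}\chi^{1/8}\le C(m/\chi)^{5/4},\qquad\text{so that}\quad T\ge c\ell^{11/5}.
\]
The bounds on the mixing times follow from these and Theorem \ref{thmA}. \qed

\section{Proof of Theorem \ref{thmA}}\label{sec6}

We write $T_N=T(t_N)$. By \eqref{tauT}, $T_N\asymp\tau(t_N)$.

\subsection{Lower bound}

\noindent{\bf Proof of Theorem \ref{thmC}.} By Proposition \ref{graphical} with $\Lambda=\Z_N$, the variable $S_t$ is compound Poisson. By Lemma \ref{long},
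\[
E[S_t]=N\int_0^tm_N(v)\,dv,\qquad {\rm Var}(S_t)\le CNT(t)M(t).
\]
We have $0\le\chi-\chi_N\le E[a^2]/N$. So \eqref{gamma} and \eqref{allmom} give $1-C\ell(t)/N\le m_N(v)/m(v)\le1$ for $v\le t$. Finally $T(t)\le C\ell(t)M(t)$ by \eqref{half}. \qed

\medskip
We now compare with the stationary process. The times at which all fitnesses exceed $t$ are separated by independent $t$-avalanches. Let $W$ be the first nonnegative such time. Decomposing according to the last negative one, under $\pi$ we get
\[
P[W=j]=P[\eta_{t,N}>j]/m_N(t),\qquad j\ge0 .
\]
So $E[W]\le CT(t)$ by Lemma \ref{long}.

Take $t$ as in Theorem \ref{thmC} and let $n_0=NM(t)/4$. Consider the event that all fitnesses exceed $t$ at some time within the next $n_0$ steps. Starting from $\pi$, its probability is at least $1-CT(t)/n_0\ge1-C\ell(t)/N$. Starting from $\nu_0\mathcal P^n$ with $n\le n_0$, its probability is at most $P[S_t\le2n_0]\le C\ell(t)/N$. Therefore
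\[
\|\nu_0\mathcal P^n-\pi\|\ge1-C\ell(t)/N\qquad(n\le n_0).
\]
Choose $t$ with $m(t)=\delta\,m(t_N)$. By \eqref{growth} and \eqref{half}, $\ell(t)\le C\delta^{1/6}N$ and $n_0\ge c\delta T_N$ for large $N$. Taking $\delta$ small, depending on $\eps$, proves the lower bound.

\subsection{Upper bound}\label{upper}

Define the levels $s_k$, $k\ge0$, by $m(s_k)=2^k$. Let $\sigma$ be the time at which the following has happened: first all fitnesses have exceeded $t_N$, and afterwards a $t_N$-avalanche with range $\Z_N$ has been completed. By Lemma \ref{fresh}, the configuration at time $\sigma$ has law $\nu_{t_N}$ and is independent of $\sigma$. Such a regeneration time can be defined with any positive level, and it has finite mean. This also shows that $\pi$ exists and is unique.

\begin{lemma}\label{regen}
For large $N$ and every initial configuration $f$, $E[\sigma]\le CT_N$.
\end{lemma}

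\pf We first bound $E[S_{t_N}]$, using Proposition \ref{graphical} with $\Lambda=\emptyset$. The jumps of type (i) contribute at most $NM(t_N)\le2T_N$. The jumps of type (ii) with level below $s_1$ contribute at most $2N$.

Consider the jumps of type (ii) with level in $[s_k,s_{k+1})$, where $k\ge1$ and $s_k\le t_N$. Since $\ell(s_k)\le CN$, we can divide $\Z_N$ into at most $CN/\ell(s_k)$ arcs of diameter at most $\ell(s_k)$. By Lemma \ref{wide}, each such jump renews the whole arc containing its site with conditional probability at least $cq(s_k)$. After that, no jump of type (ii) occurs in this arc. So the expected number of these jumps is at most
\[
\frac{CN}{\ell(s_k)q(s_k)}=\frac{CN}{\chi(s_k)} .
\]
Each has conditional mean duration at most $2m(s_k)$. By \eqref{growth},
\[
\sum_{k\ge0:\,s_k\le t_N}\frac{Nm(s_k)}{\chi(s_k)}\le C\,\frac{Nm(t_N)}{\chi(t_N)}=CT_N ,
\]
where the term $k=0$ accounts for the contribution $2N$. Thus $E[S_{t_N}]\le CT_N$.

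After time $S_{t_N}$ the process is a succession of $t_N$-avalanches which, seen from their origins, are independent and identically distributed. Each has mean duration at most $m(t_N)$. Since $\ell(t_N)=N$, each has range $\Z_N$ with probability at least $cq(t_N)$. By Wald's identity, $E[\sigma-S_{t_N}]\le Cm(t_N)/q(t_N)=CT_N$. \qed

\medskip
Two copies of the process thus reach the same law, but at different times. The following theorem, proved in Section \ref{sec7}, says that the delay is forgotten.

\begin{theorem}\label{delay}
For any $A,\eps>0$ there is $C$ such that the following holds for large $N$. If all fitnesses in $f$ exceed $t_N$, then
\[
\|\mathcal P^n(f,\cdot)-\mathcal P^{n+j}(f,\cdot)\|\le\eps\qquad\text{for } 0\le j\le AT_N,\quad n\ge CT_N .
\]
\end{theorem}

\noindent{\bf Conclusion of the proof of Theorem \ref{thmA}.} By Lemma \ref{regen} there is $A$ such that $P[\sigma>AT_N]\le\eps$ for every initial configuration. Let $n\ge(C+A)T_N$. For every $f$, the law $\mathcal P^n(f,\cdot)$ is within $\eps$ of a mixture of the laws $\nu_{t_N}\mathcal P^{n-j}$, $j\le AT_N$. By Theorem \ref{delay} it is within $2\eps$ of $\nu_{t_N}\mathcal P^n$. Averaging over $f$ shows that the same is true of $\pi$. Hence $\tmix(4\eps)\le\lceil(C+A)T_N\rceil$. \qed

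\section{Coupling of delayed copies}\label{sec7}

We keep the two copies in the same configuration and let their clocks run differently, so that the delay performs a random walk. This is the classical idea of Ornstein and Mineka, see \cite{L}. With steps of size one it would need a time of order $T_N^2$. We therefore use steps of decreasing size.

\subsection{The moves}

A \emph{move at level $s$} is a random triple $(\xi,\eta,\tilde\eta)$ such that $(\xi,\eta)$ and $(\xi,\tilde\eta)$ both have the law of the range and duration of an $s$-avalanche on $\Z_N$, and such that $\zeta=\tilde\eta-\eta$ is symmetric.

Suppose the two copies are in the same configuration, with all fitnesses above $s$. To apply the move, each copy performs an $s$-avalanche from the common minimum. They use the same range $\xi$ and the same final fitnesses, but the durations are $\eta$ and $\tilde\eta$. The intermediate steps are drawn from their conditional laws. By Lemma \ref{fresh}, each copy evolves as the Bak--Sneppen process. At the end they are again in a common configuration with all fitnesses above $s$, and the delay $\Delta$ between their clocks has changed by $\zeta$.

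The simplest example is the \emph{unit move}. Let $\beta$ be the smaller of the probabilities of the outcomes $(\{-1,0,1\},1)$ and $(\{-1,0,1\},2)$. It is positive for $s>0$. We give probability $\beta$ to each of $(\eta,\tilde\eta)=(1,2)$ and $(2,1)$, with this range, and otherwise we take $\eta=\tilde\eta$. Then $|\zeta|\le1$ and $E[\zeta^2]=2\beta$.

\begin{lemma}\label{move}
There are $c,c_0,K>0$ such that, if $m(s)\ge8$ and $\ell(s)\le c_0N$, there is a move at level $s$ with
\[
|\zeta|\le KT(s),\qquad E[\zeta^2]\ge c\,m(s)T(s).
\]
\end{lemma}

\pf All scales are evaluated at $s$, and we first work on $\Z$. By Lemma \ref{long} there are $c_1,c_2$ with $P[\eta_v\ge c_1T]\ge c_2q$ for all $v\in[s^-,s]$. By Markov's inequality, $P[\eta_v>KT]$ and $P[a_v>K\ell]$ are at most $q/K$. Take $K=4/c_2$, and call a mark $(A,k)$ \emph{good} if $c_1T\le k\le KT$ and $|A|\le K\ell$. The $\mu_v$-probability of the good marks lies between $c_2q/2$ and $q/c_1$.

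Call a trigger \emph{hidden} if its mark is good, its level is in $(s^-,s]$ and its site satisfies $|x|\le\ell$. The number of hidden triggers is Poisson, with mean $\kappa\asymp\ell q/\chi=1$. Let $\Sigma$ be the sum of their durations, and let $\tilde\Sigma$ be an independent copy of $\Sigma$. Consider the event
\[
\mathcal E=\{L_{s^-}\wedge R_{s^-}\ge(K+1)\ell\}\cap\{a_s<N\}.
\]
When the first condition holds, every hidden trigger is counted in $\eta_s$ and none of them changes the range. So $\mathcal E$ is determined by the other triggers, and on $\mathcal E$ so are $\xi_s$ and $\eta_s-\Sigma$. By Lemma \ref{wide},
\[
P[\mathcal E]\ge c_3q-\chi/N\ge c_3q/2\qquad\text{if } \ell\le c_3N/2 .
\]

On $\mathcal E\cap\{|\tilde\Sigma-\Sigma|\le KT\}$ set $\zeta=\tilde\Sigma-\Sigma$, and otherwise set $\zeta=0$. Given the other triggers, $\Sigma$ and $\tilde\Sigma$ are exchangeable. So $\zeta$ is symmetric, and $(\xi_s,\eta_s+\zeta)$ has the law of $(\xi_s,\eta_s)$. With probability $\kappa e^{-2\kappa}\ge c$, the sum $\tilde\Sigma$ has one term and $\Sigma$ has none. Therefore $E[\zeta^2]\ge cqT^2=cmT$.

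The laws on $\Z$ and on $\Z_N$ agree on $\{a_s<N\}$, and $\zeta=0$ outside this event. So the construction defines a move on $\Z_N$. \qed

\begin{lemma}\label{walk}
Repeat independently a move at level $s$ with $|\zeta|\le b$ and $E[\zeta^2]>0$, starting from $|\Delta|\le d$. Let $H\ge b$, and stop when $|\Delta|<b$ or $|\Delta|\ge H$. The second alternative has probability at most $d/H$. The expected number of steps made by the first copy is at most $2m_N(s)Hd/E[\zeta^2]$.
\end{lemma}

\pf By symmetry we may assume that initially $b\le\Delta<H$, the other cases being trivial. The stopped delay is a martingale with values in $[0,2H]$. This gives the first claim, and it shows that the final value has second moment at most $2Hd$. So the expected number of moves is at most $2Hd/E[\zeta^2]$. The second claim follows from Wald's identity. \qed

\subsection{Proof of Theorem \ref{delay}}

We start one copy from $f$ at time $0$ and the other from $f$ at time $j$, so that $\Delta=j$. Let $k_0$ be the largest $k$ with $m(s_k)\le\delta\,m(t_N)$. By \eqref{growth} we can fix $\delta\in(0,1)$ so that $\ell(s_k)\le c_0N$ for all $k\le k_0$. For large $N$ we have $k_0\ge3$. Put $b_k=KT(s_k)$. Again by \eqref{growth},
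\begin{equation}\label{bk}
b_{k_0}\asymp T_N,\qquad b_{k+1}\asymp b_k,\qquad b_k\le C2^{-(k_0-k)/2}\,T_N .
\end{equation}

Let $B\ge1$. For $k=k_0,k_0-1,\dots,3$ in turn, we run a stage as in Lemma \ref{walk}, using the move of Lemma \ref{move} at level $s_k$ with
\[
b=b_k,\qquad H=H_k=B\,b_k\,2^{(k_0-k)/4}.
\]
If a stage ends with $|\Delta|\ge H$ we declare failure. The levels decrease, so all fitnesses exceed $s_k$ when stage $k$ begins. At that moment $|\Delta|\le Cb_k$, with $C$ depending on $A$. Stage $k$ therefore fails with probability at most $CB^{-1}2^{-(k_0-k)/4}$, and its expected length is at most $CH_k$.

After stage $3$ we have $|\Delta|<b_3\le C$. We finish with a stage of unit moves at the fixed level $s_3$, with $b=1$ and $H=B$. It fails with probability at most $C/B$, and its expected length is at most $CB$.

Summing and using \eqref{bk}, the total probability of failure is at most $C/B$, and the expected total length is at most $CBT_N$. If there is no failure then $\Delta=0$, and from then on we let the two copies move together. Choose $B$ large and apply Markov's inequality. For $n$ at least a large multiple of $T_N$, the copies coincide at time $n+j$ with probability at least $1-\eps$. Their laws at that time are $\mathcal P^{n+j}(f,\cdot)$ and $\mathcal P^n(f,\cdot)$. \qed

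\section{Proof of Theorem \ref{thmD}}\label{sec8}

In this section all quantities refer to $G$, and constants depend on $|U|$. Lemma \ref{fresh}, Proposition \ref{graphical}, formula \eqref{master}, the identity $m=\exp\int\chi$, the unit move and Lemma \ref{walk} hold with the same proofs. One replaces $\{-1,0,1\}$ by $U$ and $x+A$ by $xA$.

The structure of intervals is replaced by the next lemma. An estimate on the creation of new sites under translation is also an ingredient of \cite{H1} on $\Z^d$. Our proof uses the averaging argument of \cite{CS}.

\begin{lemma}\label{newsites}
Let $A,Y\subset G$ be nonempty and let $B=YU$. If $|A|\le\min\{|B|,2V/3\}$, then
\[
\sum_{x\in A}|xB\setminus A|\ge\frac{|A||B|}{24|U|}.
\]
\end{lemma}

\pf Set $\psi(g)=|Ag\setminus A|/|A|$. Then $\psi(g^{-1})=\psi(g)$ and $\psi(gh)\le\psi(g)+\psi(h)$. The sum in the statement equals $\theta|A||B|$, where $\theta$ is the average of $\psi$ over $B$.

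For $u\in U$, sum the inequality $\psi(u)\le\psi(y)+\psi(yu)$ over $y\in Y$. Since $|B|\le|U||Y|$, this gives $\psi(u)\le2|U|\theta$. So the symmetric set $H=\{g:\psi(g)\le2|U|\theta\}$ contains $U$. By Markov's inequality, $|H|\ge\frac34|B|$.

If $H^3=H^2$ then $H^2=G$. Otherwise take $g\in H^3\setminus H^2$; then $H$ and $gH$ are disjoint subsets of $H^4$. In both cases $|H^4|\ge\frac32|A|$. Since $\sum_{g\in G}|Ag\cap A|=|A|^2$, the average of $\psi$ over $H^4$ is at least $1/3$. On the other hand $\psi\le8|U|\theta$ on $H^4$. \qed

\medskip
Call a range \emph{large} if it has more than $2V/3$ sites. Let $w(t)=P[a_t>2V/3]$ and $\chi_0(t)=E[a_t\mathbf 1_{a_t\le2V/3}]$, so that $1\le\chi\le\chi_0+Vw$. Every range has the form $YU$. By \eqref{master}, Lemma \ref{newsites} and exchangeability,
\[
\dot\chi\ge cE\big[aa'\mathbf 1_{a\le a',\,a\le2V/3}\big]\ge\tfrac c2\,\chi_0\chi .
\]
Since $\chi\le V$, we get $\int_0^\infty\chi_0\le C\log V$, and hence $\int_0^\infty w=\infty$. Choose $s<t$ with
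\[
V\int_0^sw=1,\qquad V\int_s^tw=3\log(2V).
\]
Then $m(t)\le V^C$ and $1/V\le s<t\le\log m(t)\le C\log V$. Since $w$ is nondecreasing, $w(s)\ge1/(Vs)$.

Two large sets have more than $V/3$ sites in common. So once the range is large, a site $g$ outside it is covered at level $v$ at a rate at least
\[
\sum_{x\in\xi}P[g\in x\xi']=E\big[|\xi\cap g\xi'^{-1}|\ \big|\ \xi\big]\ge Vw(v)/3 .
\]
A union bound over $g$ gives $P[\xi_t=G]\ge w(s)/2\ge V^{-C}$.

By Proposition \ref{graphical}, $E[S_t]\le V(1+t)m(t)$ from any configuration. So the regeneration time $\sigma$, defined with the level $t$, has mean at most $V^C$. The unit move at level $t$ has $\beta\ge(1-e^{-t})e^{-2|U|t}\ge V^{-C}$. By Lemma \ref{walk} with $b=1$ and $H=32d$, a delay $d\le V^C$ is removed in a polynomial number of steps with probability at least $15/16$. We conclude as at the end of Subsection \ref{upper}. \qed

\appendix
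\section{Estimates on the barriers}

Let $0<b\le1$ and $k=p+1$. Computing the integrals in \eqref{hdef} gives
\begin{align*}
h_p^+(b)&=\frac{2(1+b)^k-1-(1-b)^k+b^k}{k}-b-b^k,\\
h_p^-(b)&=\int_0^b\big((1+y)^p-1\big)\,dy+\int_{(1-b)\vee b}^{1+b}(y^p-b^p)\,dy .
\end{align*}

\begin{lemma}\label{calc}
For $0<b\le1$,
\begin{gather*}
h_1^+=2b,\qquad h_p^+\le2b+Cb^2\quad(p=2,5),\qquad h_{5/2}^+\le\tfrac94(b+b^{5/2}),\\
h_1^-\ge b,\qquad h_2^-\ge\tfrac43(b+b^2),\qquad h_{13/5}^-\ge2(b+b^{13/5}).
\end{gather*}
\end{lemma}

\pf \emph{Integer $p$.} Here $h_p^+$ is a polynomial which vanishes at $0$ with derivative $2$, and $h_1^+=2b$. For $b\le\frac12$ we have $h_1^-=2b-\frac32b^2$ and $h_2^-=b(1+b)(2-b)$. For $b\ge\frac12$ we have $h_1^-=(1+b^2)/2$ and $h_2^-=(1+b)^3/3$. The claimed bounds follow.

\emph{The case $p=5/2$.} The fifth derivative of $(1+y)^{7/2}$ is negative. So the Taylor polynomial of degree four is an upper bound at $y=b$ and a lower bound at $y=-b$. This gives
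\[
h_{5/2}^+\le2b+\tfrac54b^2+\tfrac{15}8b^3+\tfrac5{64}b^4-\tfrac57b^{7/2}
\le2b+\tfrac54b^2+\tfrac{15}8b^3-\tfrac58b^{7/2}.
\]
With $w=\sqrt b$ we obtain
\begin{align*}
\tfrac94(b+b^{5/2})-h_{5/2}^+&\ge\tfrac b8\big(2-10w^2+18w^3-15w^4+5w^5\big)\\
&=\tfrac b8(1-w)\big(2+2w-3w^2-5w^2(1-w)^2\big).
\end{align*}
This is nonnegative, because $2+2w-3w^2\ge1$ and $5w^2(1-w)^2\le5/16$.

\emph{The case $p=2.6$ and $b\le\frac12$.} Here $p(p-1)=4.16$ and $2^{-0.6}>0.65$. For $0\le y\le\frac12$, Taylor's formula gives
\[
(1+y)^p\ge1+py+2.08\,y^2,\qquad (1-y)^p\ge1-py+0.65\cdot2.08\,y^2 .
\]
Integrating, $h_p^-\ge2b+1.3\,b^2+1.8\,b^3-2b^{p+1}$. It remains to note that
\[
1.3\,b^2+1.8\,b^3\ge2\sqrt{2.34}\;b^{5/2}\ge3b^{5/2}\ge2b^p(1+b).
\]

\emph{The case $p=2.6$ and $b\ge\frac12$.} Now
\[
3.6\,\big\{h_p^--2(b+b^p)\big\}=2(1+b)^{3.6}-1-b^{3.6}-10.8\,(b+b^{2.6}).
\]
The sixth derivative of $(1+b)^{3.6}$ is positive. Its Taylor coefficients of order four and five are $0.3744$ and $-0.029952$. Hence
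\[
(1+b)^{3.6}\ge1+3.6\,b+4.68\,b^2+2.496\,b^3+0.3\,b^4 .
\]
The weighted arithmetic--geometric mean inequality gives $b^{2.6}\le0.4\,b^2+0.6\,b^3$ and $b^{3.6}\le0.4\,b^3+0.6\,b^4$. Also $b^3\le1.5\,b^2-0.5\,b$ on $[\frac12,1]$. So the expression is at least
\[
1-3.6\,b+5.04\,b^2-1.888\,b^3\ge1-2.656\,b+2.208\,b^2 ,
\]
and the last polynomial has negative discriminant. \qed

\end{document}
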